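\documentclass[a4paper,toc=bibliography]{scrartcl}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,microtype}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rs}{\rho_{\mathrm{s}}}
\newcommand{\bc}{\beta_{\mathrm{c}}}

\title{The free energy of the two-dimensional dilute Bose gas and the $\varphi^4_2$ theory}
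\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the free energy per unit volume of the two-dimensional dilute Bose gas in the thermodynamic limit up to an error of order $\rho^2\sigma^{-2}\ln\sigma$. Here $\rho$ is the density, $a$ is the scattering length and $\sigma=|\ln a^2\rho|$. The upper and lower bounds are uniform in the inverse temperature for $\beta\rho\gtrsim1$, including the Berezinskii--Kosterlitz--Thouless critical region, and they hold for every nonnegative radial potential with finite scattering length. The formula contains one universal function, which is given by the pressure of the complex $\varphi^4_2$ field theory. At the level of the free energy, this proves the classical field description of the gas predicted by Prokof'ev and Svistunov. Below the critical temperature we also obtain the next terms in the expansion of Deuchert, Mayer and Seiringer explicitly.
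\end{abstract}

\section{Introduction and main result}

\subsection{Introduction}

In two dimensions, the strength of the interaction in a dilute Bose gas with density $\rho$ and scattering length $a$ is measured by the inverse of
\begin{equation}
\sigma=|\ln a^2\rho|.
\end{equation}
The ground state energy per unit volume is $4\pi\rho^2/\sigma$ to leading order \cite{LY}. To describe what is known at a finite inverse temperature $\beta$, let
\begin{equation}
\bc=\frac{\ln\sigma}{4\pi\rho},\qquad \rs=\rho\,[1-\bc/\beta]_+ .
\end{equation}
These are the leading order expressions for the inverse Berezinskii--Kosterlitz--Thouless temperature and the superfluid density. Let $f$ and $f_0$ be the free energy densities of the interacting and the ideal gas. Mayer and Seiringer \cite[Theorem~1]{MS} proved that, for $\beta\rho\gtrsim1$ and small $a^2\rho$,
\begin{equation}\label{MS}
f(\beta,\rho)\le f_0(\beta,\rho-\rs)+\frac{4\pi}{\sigma}\left(2\rho^2-\rs^2\right)+C\rho^2\frac{\ln\sigma}{\sigma^2}.
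\end{equation}
The lower bound of Deuchert, Mayer and Seiringer \cite{DMS} has the same leading terms, but a much larger error, of order $\rho^2\sigma^{-1}\ln\ln\sigma/\ln\sigma$.

Subsequent progress concerns low temperatures. Fournais, Girardot, Junge, Morin and Olivieri \cite{FGJMO} proved, under a decay assumption on the potential, that the ground state energy equals
\begin{equation}\label{LHY}
e^{\mathrm{Bog}}(\rho)=\frac{4\pi\rho^2}{\sigma}\left(1-\frac{\ln\sigma}{\sigma}+\frac{2\gamma_{\mathrm E}+\frac12+\ln\pi}{\sigma}\right)
\end{equation}
up to $o(\rho^2/\sigma^2)$, where $\gamma_{\mathrm E}$ is Euler's constant. For potentials of finite range and $\beta/\bc$ above a sufficiently large constant, Haberberger and Junge \cite{HJ} obtained
\begin{equation}\label{HJ}
f(\beta,\rho)\le e^{\mathrm{Bog}}(\rho)+\frac1{4\pi^2\beta}\int_{\Rr^2}\ln\left(1-\e^{-\beta\sqrt{p^4+16\pi\rho p^2/\sigma}}\right)\de p+\frac{C\rho^2}{\sigma}\left(\frac{\ln\sigma}{\sigma}+\frac{\bc}{\beta}\right)^2.
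\end{equation}
We are not aware of any improvement of the lower bound in \cite{DMS} at temperatures well above $\rho/\sigma$.

For $\beta$ close to $\bc$, neither Hartree--Fock nor Bogoliubov theory is expected to give the next correction. Prokof'ev, Ruebenacker and Svistunov \cite{PRS,PS} argued that the thermodynamics in this region is governed by universal functions of the classical $|\varphi|^4$ model, and they computed these functions numerically. Classical field theories have been derived rigorously from Bose gases in a fixed volume or a trap, first with nonlocal interaction \cite{FKSS1,LNR} and then with local interaction, see \cite{FKSS2,JR,Liang} and the references there. In the two-dimensional results the potential is weak, and its range is large compared to the distance between the particles. They therefore do not cover the dilute gas.

In this article we prove that the $\varphi^4_2$ theory gives the free energy of the dilute gas in the thermodynamic limit. The result is an equality whose error is of the same order as the one in \eqref{MS}. It holds for the same potentials, hard disks included, and in the same range of temperatures. Before stating it, we define the quantum model and the classical one.

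\subsection{The model}

Let $\Lambda$ be the flat square torus of side length $L$. On the symmetric subspace of $L^2(\Lambda^N)$ we consider
\begin{equation}
H_N=-\sum_{i=1}^N\Delta_i+\sum_{i<j}v(\operatorname{dist}(x_i,x_j)),
\end{equation}
with a measurable $v:[0,\infty)\to[0,\infty]$. For $R>0$ define $a_R$ by
\begin{equation}\label{scat}
\frac{2\pi}{\ln(R/a_R)}=\inf\left\{\int_{|x|<R}\left(|\nabla j|^2+\tfrac12v|j|^2\right):\ j=1\text{ on }|x|=R\right\}.
\end{equation}
As $R\to\infty$, $a_R$ increases to the scattering length $a$. We assume that $0<a<\infty$. Then $v(|x|)\ln^2|x|$ is integrable at infinity \cite{LS}. The free energy density is
\begin{equation}
f(\beta,\rho)=-\lim_{L\to\infty,\ N/L^2\to\rho}\frac1{\beta L^2}\ln\Tr\e^{-\beta H_N}.
\end{equation}
It is convex in $\rho$ and nondecreasing in $\beta$ \cite{Ruelle}. For the ideal gas,
\begin{equation}
f_0=\mu_0\rho+\frac1{4\pi^2\beta}\int_{\Rr^2}\ln\left(1-\e^{-\beta(p^2-\mu_0)}\right)\de p,\qquad \mu_0=\frac1\beta\ln\left(1-\e^{-4\pi\beta\rho}\right).
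\end{equation}

The classical model has a mass $m>0$, a coupling $u>0$ and a parameter $\kappa\in\Rr$. Fix a smooth radial function $0\le\chi\le1$, supported in $\{|p|<1\}$ and equal to one for $|p|\le1/2$. For $h>0$ let $\varphi$ be the centered complex Gaussian field on $\Lambda$ with covariance $\chi(hp)/(p^2+m^2)$, and let $c=\Ee|\varphi(x)|^2$. The Wick ordered interaction is $U_c(|\varphi|^2)$, where
\begin{equation}
U_c(s)=\frac u2\left(s^2-4cs+2c^2\right)-\kappa(s-c).
\end{equation}
The pressure of the complex $\varphi^4_2$ theory is
\begin{equation}\label{alpha}
\alpha(u,\kappa)=\limsup_{L\to\infty}\alpha_L(u,\kappa),\qquad
\alpha_L(u,\kappa)=\lim_{h\to0}\frac1{L^2}\ln\Ee\exp\left(-\int_\Lambda U_c(|\varphi|^2)\right).
\end{equation}
This is the usual construction \cite{Simon}. The existence of $\alpha_L$ also follows from Lemma~\ref{lem-cont} below, and we take an upper limit in $L$ only to avoid invoking results on the infinite volume limit. By scaling,
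\begin{equation}
\Psi(u/m^2):=\frac1u\inf_{\kappa\in\Rr}\alpha(u,\kappa)
\end{equation}
depends only on $u/m^2$. This defines the universal function $\Psi$ on $(0,\infty)$.

\subsection{Main theorem}

We write $x\lesssim y$ for $x\le Cy$, and $O(y)$ for a quantity whose modulus is $\lesssim y$. Unless stated otherwise, constants depend at most on the number $c_0$ in the following theorem.

\begin{thm}[Free energy of the two-dimensional dilute Bose gas]\label{thm}
Let $c_0>0$, and let $v\ge0$ have scattering length $0<a<\infty$. If $a^2\rho$ is small enough, depending on $v$ and $c_0$, then for all $\beta$ with $\beta\rho\ge c_0$
\begin{equation}\label{main}
f(\beta,\rho)=f_0(\beta,\rho)+\frac{8\pi\rho^2}{\sigma}-\frac{8\pi}{\sigma\beta^2}\,\Psi\left(\frac{8\pi}{\sigma\beta|\mu_0|}\right)+O\left(\rho^2\frac{\ln\sigma}{\sigma^2}\right).
\end{equation}
\end{thm}

The argument of $\Psi$ is of order one precisely in the critical region $|\beta-\bc|\rho\lesssim1$. Outside this region the formula can be made explicit.

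\begin{prop}[Asymptotics of $\Psi$]\label{prop}
We have $0\le\Psi(\lambda)\lesssim\lambda$ for all $\lambda>0$, and for $X\ge2$
\begin{equation}\label{Psi}
\Psi\left(\e^{4\pi X}\right)=\frac{X^2}2+\frac X{4\pi}\left(\ln(2X)-1\right)+O\left(X^{8/9}\ln X\right).
\end{equation}
\end{prop}

For $\beta\ge\bc$ the argument of $\Psi$ in \eqref{main} corresponds to $X=\beta\rs+\frac{\ln8\pi}{4\pi}+O(\e^{-4\pi\beta\rho})$. This gives the following expansion.

\begin{cor}[Expansion below the critical temperature]\label{cor}
In the setting of Theorem~\ref{thm}, if $\beta\rs\ge2$, then
\begin{equation}\label{expl}
\begin{split}
f(\beta,\rho)={}&f_0(\beta,\rho)+\frac{4\pi}\sigma\left(2\rho^2-\rs^2\right)-\frac{2\rs}{\beta\sigma}\left(\ln(16\pi\beta\rs)-1\right)\\
&+O\left(\frac{(\beta\rs)^{8/9}\ln(\beta\rs)}{\beta^2\sigma}+\rho^2\frac{\ln\sigma}{\sigma^2}\right).
\end{split}
\end{equation}
\end{cor}

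For fixed $\beta/\bc>1$, the third term in \eqref{expl} is negative and of order $\rho^2\sigma^{-1}\ln\ln\sigma/\ln\sigma$. The error rate in the lower bound of \cite{DMS} is therefore optimal, whereas \eqref{MS} cannot be reversed with an error of the stated size. For $(\ln\sigma)^2\ll\beta\rho\ll\sigma/\ln\sigma$, the corollary reads
\begin{equation}
f(\beta,\rho)=\frac{4\pi\rho^2}{\sigma}-\frac\pi{24\beta^2}+\frac{2\rho}{\beta\sigma}\left(\ln\frac{\sigma}{16\pi\beta\rho}+1+o(1)\right).
\end{equation}
The right side of \eqref{HJ} has the same expansion, so the thermal correction predicted by Bogoliubov theory is correct in this range.

The error in \eqref{main} cannot be reduced uniformly in $\beta$, as one sees by letting $\beta\to\infty$ and comparing with \eqref{LHY}. We do not identify the terms of that order at positive temperature. In particular, for $\beta\rho\gg\sqrt{\sigma\ln\sigma}$ the upper bound \eqref{HJ} has a smaller error than \eqref{main}, and a lower bound of that precision is not proved here. Nor does the theorem assert that a phase transition takes place.

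Theorem~\ref{thm} and Proposition~\ref{prop} are proved in the next section.

\section{Proof of the main theorem}

\subsection{Outline of the proof strategy}

We compare both the Bose gas and the continuum field theory with a nearest neighbor $|\varphi|^4$ model on a lattice. The lattice model is ferromagnetic, which leads to moment bounds that are uniform in the volume (Sec.~\ref{ss-prel}). With these bounds we control the effect of changing the covariance (Sec.~\ref{ss-cov}) and prove Proposition~\ref{prop} (Sec.~\ref{ss-class}).

For the Bose gas we work with the pressure, and take the lattice spacing slightly smaller than the thermal wave length (Sec.~\ref{ss-par}). To bound the pressure from above, we use the kinetic energy outside the Brillouin zone to replace $v$ by a weak on-site interaction (Sec.~\ref{ss-op}). This needs no localization into boxes. The Golden--Thompson inequality then reduces the problem to a classical field together with independent Poisson variables (Sec.~\ref{ss-up}). For the opposite bound we use a mixture of coherent states with a Jastrow factor (Sec.~\ref{ss-trial}). A Legendre transform concludes the proof (Sec.~\ref{ss-final}).

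Several ideas come from earlier work. The use of the high momenta alone to soften the potential goes back to \cite{LSS}, and completing a square with the scattering solution is in the spirit of \cite{BFS,Brooks}. Monotonicity of the pressure in the covariance is the conditioning inequality of \cite{GRS}. Integration by parts was combined with correlation inequalities in \cite{BFSokal}. Coherent states and relative entropy are the basis of the variational approach to classical field limits \cite{LNR,Liang}. The box method and the use of the Jastrow factor \cite{Jastrow} follow \cite{MS}.

\subsection{Preliminaries}\label{ss-prel}

Let $L/h$ be an odd integer. Whenever we prescribe a value of $h$ independently of $L$, we mean admissible values that converge to it as $L\to\infty$. Put
\begin{equation*}
\Lambda_h=h\Zz^2/L\Zz^2,\qquad\int_h=h^2\sum_{x\in\Lambda_h},\qquad\cB=\left\{p\in\tfrac{2\pi}L\Zz^2:|p|_\infty<\pi/h\right\}.
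\end{equation*}
An even function $G$ on $\cB$ acts as a Fourier multiplier with kernel $\check G(x)=L^{-2}\sum_pG(p)\e^{ipx}$, and we write $[G]=\check G(0)$. For $G\ge0$, let $\Pp_G$ be the law of $\varphi(x)=L^{-1}\sum_p\sqrt{G(p)}\,z_p\e^{ipx}$, with independent standard complex Gaussians $z_p$, and let $\Ee_G$ be the expectation. Define
\begin{equation}
\alpha[G]=L^{-2}\ln\Ee_G\exp\left(-\int_hU_{[G]}(|\varphi|^2)\right).
\end{equation}
If $G$ is supported in $\{|p|\le1/h\}$, then $\int_h|\varphi|^{2k}=\int_\Lambda|\varphi|^{2k}$ for $k\le3$, because $6<2\pi$. For a centered complex Gaussian $\xi$ with $\Ee|\xi|^2=d$, we have
\begin{equation}\label{wick}
\Ee\,U_{c+d}(|z+\xi|^2)=U_c(|z|^2),\qquad\partial_cU_c(|z|^2)=-\partial_z\partial_{\bar z}U_c(|z|^2).
\end{equation}

The nearest neighbor covariance is $G_h=(\hat p^2+m^2)^{-1}$, where $\hat p^2=4h^{-2}\sum_i\sin^2(hp_i/2)$. On $\cB$ we have $p^2\lesssim\hat p^2\le p^2$ and $p^2-\hat p^2\lesssim h^2|p|^4$. As $L\to\infty$, $[(\hat p^2+t)^{-1}]$ converges to the lattice Green function at the origin, which we denote by $I_h(t)$. It satisfies the standard estimates
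\begin{equation}\label{green}
I_h(t)\lesssim\ln\left(1+\frac1{h^2t}\right),\qquad I_h(t)=\frac1{4\pi}\ln\frac{32}{h^2t}+O\left(h^2t|\ln h^2t|\right)\quad\text{for }h^2t\le\tfrac12.
\end{equation}
Up to an additive constant, $U_{[G_h]}(s)=\frac u2(s-\theta)^2$ with $\theta=2[G_h]+\kappa/u$. Our estimates involve two numbers $r$ and $w$ with
\begin{equation}\label{H}
r\ge w\ge\max\left\{1,\left[(\hat p^2+m^2+u)^{-1}\right]\right\},\qquad|\theta|\le r,\qquad\theta\le w\ \text{ if }m^2>u.
\end{equation}
For a translation invariant measure $\nu$, we write $\nu(\cdot)$ for the expectation and $\|\cdot\|_k$ for the norm in $L^k(\nu)$. A field without argument is evaluated at the origin.

\begin{lem}\label{lem-mom}
Assume \eqref{H} and put $q=2(\theta_++w)$. Let $W(s)=\frac u2(s-\theta)^2-\Theta(s)$, where $\Theta\ge0$ is $C^1$, $\Theta'$ grows at most linearly, and
\begin{equation}\label{Wp}
W'(s)\ge u\min\{s/2-q,\,q\}\qquad\text{for }s\ge0.
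\end{equation}
In particular, $\Theta=0$ is allowed. Let $\nu$ be the probability measure proportional to $\exp(-\int_hW(|\varphi|^2))\Pp_{G_h}$. Then
\begin{equation}\label{mom}
\|\varphi\|_{2k}^2\le2kw+16q\qquad\text{for }k=1,2,\dots
\end{equation}
If a random variable $\psi$ satisfies $\|\psi\|_{2k}\le A\|\varphi\|_{2k}$ for all $k$, then, with a constant depending on $A$,
\begin{equation}\label{six}
\nu\left(|\psi|^2(|\psi|^2-\theta)^2\right)\lesssim r^2\left(w+\|\psi-\varphi\|_2^2\right)+\frac ru\,\nu\left(\Theta(|\varphi|^2)\right).
\end{equation}
\end{lem}

\begin{proof}
Let $G=(\hat p^2+m^2+uq)^{-1}$. Then $\check G\ge0$, $\int_h\check G\le1/(uq)$ and $[G]\le w$. Gaussian integration by parts with respect to $\Pp_G$ gives
\begin{equation*}
\nu(|\varphi|^{2k})=k[G]\,\nu(|\varphi|^{2k-2})-\int_h\check G(y)\,\nu\left(|\varphi(0)|^{2k-2}\re\big(\bar\varphi(0)\varphi(y)\big)\big(W'(|\varphi(y)|^2)-uq\big)\right).
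\end{equation*}
Conditionally on all moduli $|\varphi(x)|$, the phases form a ferromagnetic plane rotator model. By the first Griffiths inequality \cite{Ginibre}, the conditional expectation of $\re\bar\varphi(0)\varphi(y)$ lies between $0$ and $|\varphi(0)||\varphi(y)|$. By \eqref{Wp}, $W'(s)-uq\ge-2uq\,1_{s<4q}$. The second term is thus at most $4\sqrt q\,\nu(|\varphi|^{2k-1})$. H\"older's inequality yields $\|\varphi\|_{2k}^2\le kw+4\sqrt q\,\|\varphi\|_{2k}$, which implies \eqref{mom}.

If $\theta\le w$, then \eqref{mom} bounds the left side of \eqref{six} by $C(w^3+r^2w)$. Assume now that $\theta>w$, so that $m^2\le u$. With $G'=(\hat p^2+m^2+u)^{-1}$, the measure $\nu$ minimizes
\begin{equation*}
\tilde\nu\mapsto S(\tilde\nu|\Pp_{G'})+\tilde\nu\left(\int_h\big(W(|\varphi|^2)-u|\varphi|^2\big)\right),
\end{equation*}
where $S(\cdot|\cdot)\ge0$ is the relative entropy. Comparison with the shift of $\Pp_{G'}$ by the constant $\sqrt\theta$ gives $\nu(W)-u\,\nu(|\varphi|^2)\le2u\theta+u(\theta w+w^2)$. Hence
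\begin{equation}\label{var}
\nu\left((|\varphi|^2-\theta)^2\right)\lesssim\theta w+\nu(\Theta)/u.
\end{equation}
By \eqref{mom} with $k=\lceil\theta/w\rceil$ and Markov's inequality, the event $|\varphi|^2+|\psi|^2>C\theta$ has probability at most $\e^{-2k}\le(w/\theta)^2$ for a suitable $C$. By Cauchy--Schwarz and \eqref{mom}, it contributes $O(\theta^2w)$ to \eqref{six}. On its complement,
\begin{equation*}
|\psi|^2(|\psi|^2-\theta)^2\lesssim\theta(|\varphi|^2-\theta)^2+\theta^2|\psi-\varphi|^2,
\end{equation*}
and \eqref{var} finishes the proof.
\end{proof}

\subsection{Changing the covariance}\label{ss-cov}

The covariances that arise from the Bose gas are not ferromagnetic. The next lemma applies to them because its proof only uses moments of the nearest neighbor model.

\begin{lem}\label{lem-cov}
Assume \eqref{H}. Let $G=KG_h$ with an even function $0\le K\le1$, and suppose that
\begin{equation*}
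\int_h|\check K|\le A,\qquad G_h-G\le\delta,\qquad[G_h-G]\le Aw,\qquad\delta ur\le A.
\end{equation*}
Then, with constants depending on $A$,
\begin{equation}\label{cov}
0\le\alpha[G_h]-\alpha[G]\lesssim\delta u^2r^2w.
\end{equation}
Moreover, there is a probability measure $\nu'$, invariant under lattice translations and phase rotations, with $\nu'(|\varphi|^6)\lesssim r^3$ and
\begin{equation}\label{nup}
L^{-2}S(\nu'|\Pp_G)+\nu'\left(U_{[G]}(|\varphi|^2)\right)\le-\alpha[G_h]+C\delta u^2r^2w.
\end{equation}
\end{lem}

\begin{proof}
Put $D=G_h-G$. A field with covariance $G_h$ is the sum of independent fields with covariances $G$ and $D$. Jensen's inequality in the second field and \eqref{wick} give the first inequality in \eqref{cov}. The second one follows from \eqref{nup} by the Gibbs variational principle.

Let $\nu$ be the measure of Lemma~\ref{lem-mom} with $\Theta=0$. Define $\nu'$ as the law of $K\varphi+\zeta$, where $\varphi$ has law $\nu$ and $\zeta$ is an independent Gaussian field with covariance $KD$. The bound on the sixth moment follows from \eqref{mom}. The same operation maps $\Pp_{G_h}$ to $\Pp_G$, and therefore $S(\nu'|\Pp_G)\le S(\nu|\Pp_{G_h})$. For $0\le t\le1$ set
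\begin{equation*}
K_t=1-t(1-K),\quad\varphi_t=K_t\varphi,\quad c_t=[K_t^2G_h],\quad E(t)=\nu\left(U_{c_t}(|\varphi_t|^2)\right).
\end{equation*}
By \eqref{wick}, $\nu'(U_{[G]})=E(1)$. Since $-\alpha[G_h]=L^{-2}S(\nu|\Pp_{G_h})+E(0)$, it remains to bound $E'(t)$.

The derivative of $U_{c_t}(|z|^2)$ with respect to $\bar z$, taken at $z=\varphi_t$, is
\begin{equation*}
J_t=u\left(|\varphi_t|^2-\theta+2([G_h]-c_t)\right)\varphi_t.
\end{equation*}
With $\eta=(1-K)\varphi$, Gaussian integration by parts gives
\begin{align}
\nu(\bar J_t\eta)&=[K_tD]\,\nu\left(\partial_z\partial_{\bar z}U_{c_t}\big|_{z=\varphi_t}\right)-\nu(\bar J_t\,DJ_0),\label{ibp1}\\
\nu(|\eta|^2)&=[(1-K)D]-\nu(\bar\eta\,DJ_0).\label{ibp2}
\end{align}
Translation invariance and Parseval's identity imply $\|DJ_0\|_2\le\delta\|J_0\|_2$. We have $\dot\varphi_t=-\eta$ and $\dot c_t=-2[K_tD]$. By \eqref{wick}, the contribution of $\dot c_t$ to $E'(t)$ cancels that of the first term in \eqref{ibp1}. Hence
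\begin{equation*}
E'(t)=2\re\nu(\bar J_t\,DJ_0)\le2\delta\|J_t\|_2\|J_0\|_2.
\end{equation*}
From \eqref{six} with $\psi=\varphi$ we get $\|J_0\|_2^2\lesssim u^2r^2w$. Then \eqref{ibp2} gives $\|\eta\|_2^2\le2[D]+\delta^2\|J_0\|_2^2\lesssim w$. Finally we apply \eqref{six} with $\psi=\varphi_t$, which is allowed because $\int_h|\check K_t|\le1+A$. Since $0\le[G_h]-c_t\le2[D]\lesssim w$, this yields $\|J_t\|_2^2\lesssim u^2r^2w$.
\end{proof}

To check the assumption on $\check K$, suppose that $K\in C^2(\Rr^2)$ is supported in $\{|p|\le1/h\}$ and that, for some $\ell\ge h$,
\begin{equation}\label{ker}
|\nabla^kK(p)|\lesssim\ell^k(1+\ell|p|)^{-2}\qquad\text{for }k=0,1,2.
\end{equation}
Cauchy--Schwarz with the weight $1+|x|^2/\ell^2$ and Parseval's identity show that the kernel of $K$ on $h\Zz^2$ has bounded $L^1$ norm. Periodization then gives $\int_h|\check K|\lesssim1$. For $h\le h'\le3h$, the function
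\begin{equation}\label{K1}
K(p)=\chi(h'p)\,\frac{\hat p^2+m^2}{p^2+m^2}
\end{equation}
satisfies \eqref{ker} with $\ell=h$, uniformly in $m$, because $p^2-\hat p^2$ vanishes to fourth order at zero.

\begin{lem}\label{lem-cont}
The limit $\alpha_L$ in \eqref{alpha} exists. It is nonnegative and jointly convex in $(u,\kappa)$. If \eqref{H} holds and $h^2ur\le A$, then, with a constant depending on $A$,
\begin{equation}\label{cont}
|\alpha_L(u,\kappa)-\alpha[G_h]|\lesssim h^2u^2r^2w.
\end{equation}
\end{lem}

\begin{proof}
Let $h_k=3^{-k}h$. For $h_k\le h'\le3h_k$, the covariance $G^{h'}=\chi(h'p)/(p^2+m^2)$ satisfies $0\le G_{h_k}-G^{h'}\lesssim h_k^2$, and hence $[G_{h_k}-G^{h'}]\lesssim1$, uniformly in $m$. The value $h'=h_k$ is allowed for both $k$ and $k+1$. Thus $[G_{h_{k+1}}]-[G_{h_k}]=O(1)$, and \eqref{H} holds for $h_k$ with $r+Ck$ and $w+Ck$. Lemma~\ref{lem-cov} gives
\begin{equation*}
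\big|\alpha[G_{h_k}]-\alpha[G^{h'}]\big|\lesssim9^{-k}h^2u^2(r+k)^2(w+k).
\end{equation*}
The quantity $\alpha[G^{h'}]$ does not depend on the lattice, and equals the expression under the limit in \eqref{alpha} with cutoff $h'$. Summation over $k$ proves convergence and \eqref{cont}. For given $u,\kappa,m,L$, the hypotheses hold for small $h$ with $r=w$ of order $|\ln h|$, so the limit always exists. Nonnegativity follows from Jensen's inequality and convexity from H\"older's inequality.
\end{proof}

\subsection{Bounds on the classical pressure}\label{ss-class}

We obtain lower bounds on $\alpha$ from Gaussian trial measures in the Gibbs variational principle. In \eqref{alpha}, replace $m^2$ by $m^2\e^{-4\pi y_1}$ in the covariance of $\re\varphi$ and by $m^2\e^{-4\pi y_2}$ in that of $\im\varphi$, and shift the field by a constant $\sqrt b\ge0$. As $h\to0$ and $L\to\infty$, the variances of the two components change by $y_1/2$ and $y_2/2$. Evaluating the relative entropy and the Wick polynomials, we find
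\begin{equation}\label{gauss}
\begin{split}
\alpha(u,\kappa)\ge{}&\kappa\left(b+\frac{y_1+y_2}2\right)-m^2b-\frac{m^2}{8\pi}\sum_{i=1}^2\left(\e^{-4\pi y_i}-1+4\pi y_i\right)\\
&-\frac u2\left(b^2+b(3y_1+y_2)+\frac{3y_1^2+2y_1y_2+3y_2^2}4\right).
\end{split}
\end{equation}

\begin{lem}\label{lem-alpha}
Let $y=\frac1{4\pi}\ln(1+u/m^2)$. Then
\begin{equation}\label{abounds}
|\kappa|y-uy(1+y)\le\alpha(u,\kappa)\lesssim u\left(1+y+|\kappa|/u\right)^2,\qquad\alpha(u,0)\lesssim uy(1+y).
\end{equation}
\end{lem}

\begin{proof}
For the lower bound take $b=0$ and $y_1=y_2=\pm y$ in \eqref{gauss}, and use $\e^z-1-z\le|z|(\e^{|z|}-1)$.

For the first upper bound put $r_0=1+y+|\kappa|/u$ and $h^{-2}=m^2+ur_0$. By \eqref{green}, we have $[G_h]\lesssim r_0$ for large $L$, and \eqref{H} holds with $r=w=Cr_0$. Since $U_{[G_h]}\ge-Cur_0^2$, the claim follows from Lemma~\ref{lem-cont}. It implies the last bound if $u\ge m^2$.

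If $u<m^2$ and $\kappa=0$, take $h=1/m$ and $r=w=3$. Lemma~\ref{lem-cov} with $K=0$ and $\delta=m^{-2}$, combined with Lemma~\ref{lem-cont}, gives $\alpha(u,0)\lesssim u^2/m^2\lesssim uy$.
\end{proof}

Since $\alpha_L$ is convex and nonnegative, upper bounds at the corners of a rectangle in the $(u,\kappa)$ plane give Lipschitz bounds in its interior. By Lemma~\ref{lem-alpha}, these are uniform for large $L$.

\begin{proof}[Proof of Proposition~\ref{prop}]
The first statement follows from $\alpha\ge0$ and the last bound in \eqref{abounds}. For \eqref{Psi} we may thus assume that $X$ is large. Let $u=1$ and $m^2=\e^{-4\pi X}$. In \eqref{gauss} choose
\begin{equation*}
y_1=-X-\frac{\ln(2X)}{4\pi},\qquad y_2=-X,\qquad b=-\frac{y_1+y_2}2.
\end{equation*}
The dependence on $\kappa$ drops out, and we obtain the lower bound in \eqref{Psi} with an error $O(\ln^2X)$.

For the upper bound take $h^{-2}=X^{10/9}$. Let $n$ be an odd integer of order $X^{2/9}$, and let $L/h$ be an odd multiple of $n$. For large $L$, $c:=[G_h]=X+O(\ln X)$. We choose $\kappa=-c$. This value converges as $L\to\infty$, so its dependence on $L$ is harmless by the Lipschitz bound. Then $\theta=c$, and \eqref{H} holds with $r=CX$ and $w=C\ln X$. By Lemma~\ref{lem-cont},
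\begin{equation}\label{lap1}
\alpha_L(1,-c)\le\frac{c^2}2+L^{-2}\ln\Ee_{G_h}\exp\left(-\frac12\int_h(|\varphi|^2-c)^2\right)+CX^{8/9}\ln X.
\end{equation}
Divide the lattice into blocks of $n\times n$ sites. In the Gaussian weight we drop the mass term and the bonds between blocks. The second term in \eqref{lap1} is then at most $[\ln(h^2\hat p^2+h^2m^2)]+(nh)^{-2}\ln Z$, where
\begin{equation*}
Z=\int\e^{-\cS}\prod_x\frac{\de^2\varphi_x}\pi,\qquad\cS=\sum_{\langle x,x'\rangle}|\varphi_x-\varphi_{x'}|^2+\frac{h^2}2\sum_x(|\varphi_x|^2-c)^2,
\end{equation*}
and the sums run over the bonds and sites of one block.

Let $E=C_1n^2\ln X$. For large $C_1$, the region $\cS>E$ contributes at most $\e^{-E/2}(C/h)^{n^2}\le10^{-n^2}$ to $Z$. In the region $\cS\le E$ write $\varphi_x=R_x\e^{i\phi_x}$, and put $\delta=\sqrt E/(hc)\lesssim X^{-2/9}\ln X$. There $R_x=\sqrt c\,(1+O(\delta))$. Since $h^2c\le1$, neighboring phases differ by $O(\delta)$ modulo $2\pi$. They can therefore be lifted to a real function on the block with differences $O(\delta)$ and with one value in $[0,2\pi)$. If $\mathcal L\ge0$ denotes the graph Laplacian of the block, we have
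\begin{equation*}
\cS\ge(1-C\delta)\left(\big\langle R-\sqrt c,(\mathcal L+2h^2c)(R-\sqrt c)\big\rangle+c\langle\phi,\mathcal L\phi\rangle\right).
\end{equation*}
Gaussian integration gives
\begin{equation*}
Z\lesssim n\sqrt c\,\e^{C\delta n^2}\det(\mathcal L+2h^2c)^{-1/2}\,{\det}'(\mathcal L)^{-1/2},
\end{equation*}
where the prime omits the zero eigenvalue. The contribution of $\cS>E$ has been absorbed, as all eigenvalues are at most $10$.

The eigenvalues of $\mathcal L$ are the values of $h^2\hat p^2$ at $p\in\frac\pi{nh}\{0,\dots,n-1\}^2$. By monotonicity in each coordinate, the logarithms of the two determinants differ from the corresponding integrals by $O(n\ln X)$. For large $L$, the second term in \eqref{lap1} is therefore at most
\begin{equation*}
\int_0^{m^2}I_h(t)\de t-\frac12\int_0^{2c}I_h(t)\de t+Ch^{-2}\left(\delta+\frac{\ln X}n\right).
\end{equation*}
By \eqref{green}, $I_h(t)=c-X-\frac{\ln t}{4\pi}+O(h^2X\ln X)$ for $t\le2c$. The right side of \eqref{lap1} is thus bounded by
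\begin{equation*}
\frac{X^2}2-\frac{(c-X)^2}2+\frac c{4\pi}(\ln(2c)-1)+CX^{8/9}\ln X,
\end{equation*}
which proves the upper bound in \eqref{Psi}.
\end{proof}

\subsection{Choice of parameters}\label{ss-par}

We return to the Bose gas and choose the unit of length so that $\beta=1$. Put
\begin{equation}
g=\frac{8\pi}\sigma,\qquad m^2=|\mu_0|,\qquad y=\frac1{4\pi}\ln\left(1+\frac g{m^2}\right),\qquad\cE=g^2\rho^2\ln\sigma.
\end{equation}
Until the last step of the proof we assume that
\begin{equation}\label{range}
c_0\le\rho\le\epsilon_1/g,
\end{equation}
where the small constant $\epsilon_1\le1$ will be fixed in Sec.~\ref{ss-up}. We always take first $\sigma$ and then $L$ large. Note that $\e^{-4\pi\rho}\le m^2\lesssim1$, so that $1+y\lesssim\rho$, and that $\ln(1/a)=\sigma/2+O(\ln\sigma)$.

By Lemma~\ref{lem-alpha}, there is $\kappa_0=Cg\rho$ such that
\begin{equation}\label{window}
\alpha(g,\kappa)\ge\alpha(g,0)+g\rho y\qquad\text{for }|\kappa|\ge\kappa_0.
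\end{equation}
Let $P(\mu)=\sup_{\rho'}(\mu\rho'-f(1,\rho'))$ be the pressure. With $\mu=-m^2+2g\rho+\kappa$ and $f_0=f_0(1,\rho)$, define
\begin{equation}
\Phi(\kappa)=P(\mu)-\mu\rho+f_0+g\rho^2.
\end{equation}
In the next three subsections we prove that
\begin{equation}\label{goal}
|\Phi(\kappa)-\alpha(g,\kappa)|\lesssim\cE\qquad\text{for }|\kappa|\le\kappa_0.
\end{equation}

Fix such a $\kappa$, and choose $h^{-2}=40\ln\sigma$. Let $\gamma(p)=(\e^{p^2+m^2}-1)^{-1}$, and let $G$ be either of the functions $\gamma(p)$ and $\chi(hp)\gamma(p)$ on $\cB$. Then
\begin{equation}
c:=[G]=\rho+O(\sigma^{-10}),\qquad[\ln(1+G)]=-f_0-m^2\rho+O(\sigma^{-10}).
\end{equation}
Since $0\le t^{-1}-(\e^t-1)^{-1}\le\min\{1/2,1/t\}$ for $t>0$, we also have
\begin{equation}\label{dd}
0\le G_h-G\lesssim1,\qquad d:=[G_h-G]\lesssim\ln\ln\sigma.
\end{equation}

Each of the two bounds in \eqref{goal} will involve a coupling $u=g+O(g^2\ln\sigma)$ and a chemical potential $\mu'=\mu+O(g^2)$. Given these, put $\theta_0=(\mu'+m^2)/u=O(\rho)$ and $\kappa'=u(\theta_0-2c)$. From now on, $U_c$, $\theta$ and $\alpha[\,\cdot\,]$ refer to the parameters $(u,\kappa')$. Then $\theta=\theta_0+2d$ and
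\begin{equation}\label{V}
V(s):=\frac u2s^2-u\theta_0s=U_c(s)-u\theta_0c+uc^2.
\end{equation}
Condition \eqref{H} holds, together with $d\le w$, for
\begin{equation}
r=C(\rho+\ln\ln\sigma),\qquad w=C\left(\min\{\rho,\ln\sigma\}+\ln\ln\sigma\right).
\end{equation}
This follows from \eqref{green} and the fact that $m^2>u$ implies $\rho\le\ln\sigma$. Distinguishing the cases $\rho\ge\ln\ln\sigma$ and $\rho<\ln\ln\sigma$, we find
\begin{equation}
u^2r^2w\lesssim\cE,\qquad ur\lesssim\epsilon_1.
\end{equation}

On the rectangle $[g/2,2g]\times[-3\kappa_0,3\kappa_0]$ we have $0\le\alpha_L\lesssim g\rho^2$. By convexity,
\begin{equation*}
|\alpha_L(u,\kappa')-\alpha_L(g,\kappa)|\lesssim\rho^2|u-g|+\rho|\kappa'-\kappa|\lesssim\cE.
\end{equation*}
Together with Lemma~\ref{lem-cont}, this gives
\begin{equation}\label{Q}
Q_L:=[\ln(1+G)]+u\theta_0c-uc^2+\alpha[G_h]=\mu\rho-f_0-g\rho^2+\alpha_L(g,\kappa)+O(\cE).
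\end{equation}
To prove \eqref{goal}, it thus suffices to show $P(\mu)\le\limsup_LQ_L+C\cE$ for one choice of $(G,u,\mu')$, and $P(\mu)\ge\limsup_LQ_L-C\cE$ for another.

\subsection{Reduction to an on-site interaction}\label{ss-op}

In this subsection and the next we take $G=\gamma$, $\mu'=\mu+g^2$ and $u=g(1-A_0g\ln\sigma)$, with a large constant $A_0$. Set
\begin{equation}
\omega=\frac u{2h^2},\qquad\omega_0=\omega(1+32\omega),\qquad\vartheta=h^2\theta_0,\qquad M=\frac1{100\,\omega}.
\end{equation}
For integers $n\ge0$ define $\bar n=(n-1)\min\{1,M/n\}$ and
\begin{equation}\label{F}
F(n)=\omega_0n\bar n-2\omega\vartheta n-\omega^2n(\bar n-\vartheta)^2.
\end{equation}
Let $a_p$ be the annihilation operators of plane waves on the Fock space over $L^2(\Lambda)$. We split $a_x=L^{-1}\sum_p\e^{ipx}a_p$ as $b_x+a_x^>$, where $b_x$ contains the momenta in $\cB$. For every $x\in\Lambda$, the operator $hb_x$ annihilates a normalized mode, with occupation number $n_x=h^2b_x^*b_x$. The modes with $x\in\Lambda_h$ are orthonormal.

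\begin{lem}\label{lem-op}
Let $\varepsilon(p)=p^2+m^2$ for $p\in\cB$, and $\varepsilon(p)=|p|/h$ otherwise. If $A_0$ is large enough, then for every $N$
\begin{equation}\label{op}
H_N-\mu N\ge\sum_p\varepsilon(p)a_p^*a_p+h^{-2}\int_\Lambda F(n_x)\de x.
\end{equation}
\end{lem}

\begin{proof}
By monotone convergence and weak lower semicontinuity in \eqref{scat}, there is a bounded radial potential $0\le\tilde v\le v$ of finite range with scattering length $\tilde a\ge a/2$. Its range is a multiple of $a$ that depends only on $v$, so it is exponentially small in $\sigma$. Let $j>0$ be the radial solution of $\Delta j=\frac12\tilde vj$ that equals $\frac1{2\pi}\ln(|x|/\tilde a)$ for large $|x|$. Then $\tau=\frac12\tilde vj$ is a probability density, and Newton's theorem gives
\begin{equation}\label{newton}
j(x)=\frac1{2\pi}\int\ln\left(|x-x'|/\tilde a\right)\tau(x')\de x'.
\end{equation}
The Fourier transform $\hat\tau$ is real, $|\hat\tau|\le1$, and $|\hat\tau-1|\le\sigma^{-10}$ on $\cB$.

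We write $|T|^2=T^*T$, $2\re T=T+T^*$ and $\Nn_>=\sum_{p\notin\cB}a_p^*a_p$. Define
\begin{equation*}
B_x=\omega_0h^2b_x^2\min\{1,M/n_x\},\qquad e_x=L^{-1}\sum_p\left(\hat\tau(p)-1_\cB(p)\right)\e^{ipx}a_p.
\end{equation*}
Then $\|B_x\|\le\omega_0M\le1$, and $B_x$ commutes with $a_p$ and $a_p^*$ for $p\notin\cB$. Also, $\int\tau(z)a_{x+z}\de z=b_x+e_x$. Integrating the inequality $\frac12\tilde v(z)|a_{x+z}a_x-j(z)B_x|^2\ge0$, we see that the interaction in $H_N$ is bounded from below by
\begin{equation}\label{square}
\int_\Lambda\left(2\re B_x^*\left(b_x^2+b_x(a_x^>+e_x)+a_x^>e_x\right)-|B_x|^2\int j\tau\right)\de x.
\end{equation}

\emph{The term with $b_x(a_x^>+e_x)$.} We have $b_x^*B_x=T_x+\omega_0\vartheta b_x$ with $T_x=\omega_0b_x(\bar n_x-\vartheta)$, and
\begin{equation*}
\int b_x^*(a_x^>+e_x)\de x=\sum_{p\in\cB}(\hat\tau(p)-1)a_p^*a_p,\qquad\int|a_x^>+e_x|^2\de x\le4\Nn_>+\sigma^{-20}N.
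\end{equation*}
Since $\omega_0|\vartheta|\lesssim1$ and $h^2|T_x|^2=\omega_0^2n_x(\bar n_x-\vartheta)^2$, Cauchy--Schwarz gives
\begin{equation}\label{cubic}
2\re\int B_x^*b_x(a_x^>+e_x)\de x\ge-4\omega_0^2\int n_x(\bar n_x-\vartheta)^2\de x-h^{-2}\Nn_>-\sigma^{-9}N.
\end{equation}

\emph{The term with $a_x^>e_x$.} For a large universal constant $C_1$, the function
\begin{equation*}
\hat Y(p)=(p^2+h^{-2})^{-1}+C_1h^{-1}(p^2+h^{-2})^{-3/2}
\end{equation*}
satisfies $\hat Y(p)^{-1}\le p^2-|p|/h-2h^{-2}$ for $|p|\ge\pi/h$. Its kernel $Y$ on $\Lambda$ is the periodization of $\frac1{2\pi}(K_0(|x|/h)+C_1\e^{-|x|/h})$, where $K_0$ is the modified Bessel function. Hence $Y\ge0$, $\int Y\lesssim h^2$, and $Y(x)\le\frac1{2\pi}\ln(h/|x|)+C$ for $|x|\le h$.

With $D_p=L^{-1}\int\e^{-ipx}(a_x^>)^*B_x\de x$, we have $\int B_x^*a_x^>e_x\de x=\sum_p(\hat\tau(p)-1_\cB(p))D_p^*a_p$. Cauchy--Schwarz for each $p$ gives
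\begin{equation}\label{pair}
2\re\int B_x^*a_x^>e_x\de x\ge-\sum_p\hat Y(p)\hat\tau(p)^2|D_p|^2-\sum_{p\notin\cB}\hat Y(p)^{-1}a_p^*a_p-\sigma^{-9}N.
\end{equation}
Let $\tilde Y=\tau*Y*\tau\ge0$. The first sum on the right side equals
\begin{equation*}
\iint\tilde Y(x-x')\,B_x^*\left(\Pi(x-x')+(a_{x'}^>)^*a_x^>\right)B_{x'}\de x\de x',
\end{equation*}
where $\Pi$ is the kernel of the projection onto the momenta outside $\cB$. The Fourier coefficients of $\tilde Y\Pi$ are at most $L^{-2}\sum_p\hat Y(p)\hat\tau(p)^2=\tilde Y(0)$. The part containing $\Pi$ is therefore at most $\tilde Y(0)\int|B_x|^2\de x$. The expectation of the other part in a vector $\psi$ is
\begin{equation*}
\iint\tilde Y(x-x')\left\langle B_xa_{x'}^>\psi,B_{x'}a_x^>\psi\right\rangle\de x\de x'\le\|Y\|_{L^1}\langle\psi,\Nn_>\psi\rangle\lesssim h^2\langle\psi,\Nn_>\psi\rangle.
\end{equation*}

\emph{Collecting the terms.} By \eqref{newton}, the total coefficient of $-\int|B_x|^2\de x$ is
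\begin{equation*}
\Sigma:=\int j\tau+\tilde Y(0)\le\frac1{2\pi}\ln\frac h{\tilde a}+C\le\frac2g+C\ln\sigma.
\end{equation*}
Since $\omega\lesssim g\ln\sigma$, we have $\Sigma\omega_0h^2\le1$ for large $A_0$. Therefore
\begin{equation*}
2\re B_x^*b_x^2-\Sigma|B_x|^2\ge h^{-2}\omega_0n_x\bar n_x.
\end{equation*}
The errors $\sigma^{-9}N$ are covered by the change from $\mu$ to $\mu'$. After adding the kinetic energy, the coefficient of $a_p^*a_p$ for $p\notin\cB$ is at least $|p|/h+h^{-2}-Ch^2-\mu'\ge\varepsilon(p)$. For $p\in\cB$ it is at least $p^2-\mu'=\varepsilon(p)-2\omega\vartheta$. Finally, $\sum_{p\in\cB}a_p^*a_p=h^{-2}\int n_x\de x$ and $4\omega_0^2\le h^{-2}\omega^2$. This proves \eqref{op}.
\end{proof}

\subsection{Upper bound on the pressure}\label{ss-up}

The Gibbs state of $H_N$ is translation invariant. In this state, the last term in \eqref{op} thus has the same expectation as $\sum_{x\in\Lambda_h}F(n_x)$. The Gibbs variational principle on Fock space and the Golden--Thompson inequality give
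\begin{equation}
\Tr\e^{-(H_N-\mu N)}\le\Tr\left(\e^{-\sum_p\varepsilon(p)a_p^*a_p}\,\e^{-\sum_{x\in\Lambda_h}F(n_x)}\right).
\end{equation}
The momenta outside $\cB$ contribute a factor $\exp(O(\sigma^{-10})L^2)$. The free Gibbs state of the remaining modes is the average of the coherent states $|\varphi\rangle\langle\varphi|$ with respect to $\Pp_\gamma$. In a coherent state, the $n_x$ with $x\in\Lambda_h$ are independent Poisson variables with means $h^2|\varphi(x)|^2$. Let $\mathsf E_t$ denote the expectation over a Poisson variable $n$ with mean $t$. We conclude that
\begin{equation}\label{GT}
P(\mu)\le\limsup_{L\to\infty}\left([\ln(1+\gamma)]+L^{-2}\ln\Ee_\gamma\prod_{x\in\Lambda_h}\mathsf E_{h^2|\varphi(x)|^2}\,\e^{-F(n)}\right)+C\sigma^{-10}.
\end{equation}

\begin{lem}\label{lem-poi}
Let $\epsilon=10^{-6}$ and $t_1=\epsilon/\omega$, and assume that $|\vartheta|+1\le t_1/2$. Let $W_0$ be the function that equals
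\begin{equation*}
W_*(t)=\omega(t^2-2\vartheta t)-8\omega^2t(t-\vartheta)^2
\end{equation*}
for $t\le t_1$ and is continued by its tangent for $t\ge t_1$. Then, for all $t\ge0$,
\begin{equation}\label{poi}
-\ln\mathsf E_t\,\e^{-F(n)}\ge W_0(t)-\e^{-M/2}.
\end{equation}
\end{lem}

\begin{proof}
The polynomial $W_*$ is convex on $[0,256t_1]$, so $W_*\ge W_0$ there. Moreover, $W_0(t)\le tW_*'(t_1)\le3\epsilon t$ for all $t$. For $n\ge1$ we have $\min\{n,M\}-1\le\bar n\le M$ and $\omega(\bar n-\vartheta)^2\le\bar n/2+|\vartheta|$. Hence
\begin{equation}\label{Flow}
F(n)\ge\frac\omega2n\left(\min\{n,M\}-1-6|\vartheta|\right)\ge16\epsilon(n-128t_1).
\end{equation}
For the last step, note that the middle expression is at least $16\epsilon n$ if $n\ge64t_1$, and at least $-16\epsilon n$ otherwise. For $t\ge256t_1$, the left side of \eqref{poi} is therefore at least $t(1-\e^{-16\epsilon})-8\epsilon t\ge3\epsilon t$. This proves \eqref{poi} in that range.

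Now let $t\le256t_1$ and $\lambda=2\omega(t-\vartheta)$. For $n\le M$ we have $F(n)\ge\omega(t^2-2\vartheta t)+F_1+F_2$, where
\begin{align*}
F_1&=\lambda(n-t)-\tfrac12\lambda^2n,\\
F_2&=\omega\left((n-t)^2-n\right)+32\omega^2n(n-1)-2\omega^2n(n-1-t)^2\,1_{n\le M}.
\end{align*}
Since $|\lambda|\le10^{-3}$,
\begin{equation*}
\ln\mathsf E_t\,\e^{-2F_1}=t\left(2\lambda+\e^{-2\lambda+\lambda^2}-1\right)\le4\lambda^2t.
\end{equation*}
Using $\omega M=1/100$, we find $F_2\ge-\omega(t+2)\ge-1$ for all $n$. The variable $(n-t)^2-n$ has mean zero and variance $2t^2$. Furthermore,
\begin{gather*}
\mathsf E_t\,n(n-1)=\mathsf E_t\,n(n-1-t)^2=t^2,\\
\mathsf E_t\,n^2(n-1)^2\le t^2(t+2)^2,\qquad\mathsf E_t\,n(n-1-t)^4=t^2(1+3t).
\end{gather*}
It follows that $\mathsf E_tF_2\ge30\omega^2t^2$ and $\mathsf E_tF_2^2\le12\omega^2t^2$. Since $\e^{-2z}\le1-2z+5z^2$ for $z\ge-1$, we obtain $\mathsf E_t\,\e^{-2F_2}\le1$. Cauchy--Schwarz now gives $\mathsf E_t(\e^{-F}1_{n\le M})\le\e^{-W_*(t)}$.

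For $n>M$ we have $F(n)\ge0$ by \eqref{Flow}. The probability of this event is at most $\e^{-M+2t}\le\e^{-M/2}\e^{-W_*(t)}$. Adding the two contributions proves \eqref{poi}.
\end{proof}

Since $\omega|\vartheta|\lesssim g\rho$, the lemma applies if $\epsilon_1$ is small. Write $h^{-2}W_0(h^2s)=V(s)-\Theta(s)$, with $V$ as in \eqref{V}, and let $s_1=2\epsilon/u\ge2|\theta_0|$. Then $\Theta$ is $C^1$, with
\begin{equation*}
\Theta(s)=2u^2s(s-\theta_0)^2\quad\text{for }s\le s_1,\qquad\Theta''(s)=u\quad\text{for }s>s_1.
\end{equation*}
In particular,
\begin{equation}\label{Theta}
0\le\Theta(s)\lesssim u^2s(s-\theta_0)^2,\qquad(s\Theta'(s))'\ge-2u^2\theta_0^2.
\end{equation}
Let $\xi$ be a Gaussian field with covariance $G_h-\gamma$. Since $\partial_z\partial_{\bar z}\Theta(|z|^2)$ equals $(s\Theta')'$ at $s=|z|^2$, we have
\begin{equation*}
\Ee\,\Theta(|z+\xi(x)|^2)\ge\Theta(|z|^2)-2u^2\theta_0^2d.
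\end{equation*}
Here $u^2\theta_0^2d\lesssim\cE$. By \eqref{wick} and Jensen's inequality in $\xi$,
\begin{equation}\label{lift}
\begin{split}
L^{-2}\ln\Ee_\gamma\,\e^{-\int_h(U_c-\Theta)(|\varphi|^2)}&\le L^{-2}\ln\Ee_{G_h}\e^{-\int_h(U_{c+d}-\Theta)(|\varphi|^2)}+C\cE\\
&\le\alpha[G_h]+\nu(\Theta)+C\cE.
\end{split}
\end{equation}
In the last line, $\nu$ is the measure of Lemma~\ref{lem-mom} for $W(s)=\frac u2(s-\theta)^2-\Theta(s)$, and we used Jensen's inequality for $\nu$.

We check that $W$ satisfies \eqref{Wp}. For $s\le s_1$ we have $|\Theta'(s)|\le\frac u2|s-\theta_0|$, and therefore
\begin{equation*}
W'(s)\ge\frac u2s-\frac{3u}2(\theta_0)_+-2ud\ge u\left(\frac s2-q\right).
\end{equation*}
For $s\ge s_1$ the derivative $W'$ is constant, and $s_1\ge4q$ if $\epsilon_1$ is small. So Lemma~\ref{lem-mom} applies. Together with \eqref{Theta}, it yields
\begin{equation*}
\nu(\Theta)\lesssim u^2\nu\left(|\varphi|^2(|\varphi|^2-\theta)^2\right)+u^2d^2r\lesssim u^2r^2w+ur\,\nu(\Theta).
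\end{equation*}
We now fix $\epsilon_1$ so small that, in addition to the previous requirements, the last term can be absorbed into the left side. Then $\nu(\Theta)\lesssim\cE$. Since also $h^{-2}\e^{-M/2}\lesssim\cE$, combining \eqref{GT}, \eqref{poi}, \eqref{V} and \eqref{lift} gives
\begin{equation}\label{Pup}
P(\mu)\le\limsup_{L\to\infty}Q_L+C\cE.
\end{equation}

\subsection{Trial state and box method}\label{ss-trial}

For the opposite bound we take $G=\chi(hp)\gamma$, $\mu'=\mu$ and $u=g(1+A_0g\ln\sigma)$, again with a large constant $A_0$. The ratio $G/G_h$ is the product of \eqref{K1}, with $h'=h$, and $(p^2+m^2)\gamma(p)$. It satisfies \eqref{ker} with $\ell=1$. By \eqref{dd}, Lemma~\ref{lem-cov} applies with $\delta\lesssim1$ and provides a measure $\nu'$. We average $\nu'$ over all translations of $\Lambda$. This does not increase the relative entropy. It also preserves $\nu'(|\varphi|^{2k})$ for $k\le3$, because $G$ is supported in $\{|p|\le1/h\}$.

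Consider the state $\Gamma=\int|\varphi\rangle\langle\varphi|\de\nu'(\varphi)$ on Fock space, and let $S(\Gamma)=-\Tr\Gamma\ln\Gamma$. The same construction applied to $\Pp_G$ gives the free Gibbs state with dispersion relation $\ln(1+1/G(p))\ge p^2+m^2$. By monotonicity of the relative entropy,
\begin{equation*}
\nu'\left(|\nabla\varphi|^2+m^2|\varphi|^2\right)-L^{-2}S(\Gamma)+[\ln(1+G)]\le L^{-2}S(\nu'|\Pp_G).
\end{equation*}
With \eqref{nup} and \eqref{V}, we obtain
\begin{equation}\label{soft}
L^{-2}S(\Gamma)-\nu'\left(|\nabla\varphi|^2-\mu|\varphi|^2+\frac u2|\varphi|^4\right)\ge Q_L-C\cE.
\end{equation}
We will also use that $r\lesssim\sigma$, $\nu'(|\varphi|^6)\lesssim r^3$ and $\nu'(|\nabla\varphi|^2)\lesssim r/h^2$.

\emph{Localization.} Let $b=\sigma^2$, and let $\ell\in[\sigma^6,2\sigma^6]$ be such that $L/\ell$ is an integer. Choose a smooth function $0\le\eta\le1$, supported in a square $\Omega$ of side $\ell+2b$, with $|\nabla\eta|\lesssim1/b$ and $\sum_{k\in\ell\Zz^2}\eta(\cdot-k)^2=1$. The map $\varphi\mapsto(\eta(\cdot-k)\varphi)_k$ is an isometry from $L^2(\Lambda)$ into a direct sum of $(L/\ell)^2$ copies of $L^2(\Omega)$. Its second quantization maps $\Gamma$ to a state with the same entropy, whose marginals are all translates of
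\begin{equation*}
\Gamma_1=\int|\eta\varphi\rangle\langle\eta\varphi|\de\nu'(\varphi).
\end{equation*}
Subadditivity gives $S(\Gamma_1)\ge(\ell/L)^2S(\Gamma)$. For $\psi=\eta\varphi$, translation invariance implies
\begin{equation}\label{loc}
\begin{gathered}
\nu'\left(\|\psi\|_{L^2}^2\right)=\ell^2\nu'(|\varphi|^2),\qquad\nu'\left(\|\psi\|_{L^{2k}}^{2k}\right)\le\ell^2\nu'(|\varphi|^{2k}),\\
\nu'\left(\|\nabla\psi\|_{L^2}^2\right)\le\ell^2\left(\nu'(|\nabla\varphi|^2)+Cr/b^2\right).
\end{gathered}
\end{equation}

\emph{Correlations.} Let $R=\sigma^{-20}$, and let $j$ now denote the minimizer in \eqref{scat}, extended by $1$. It satisfies $0\le j\le1$. The integrability of $v\ln^2|x|$ at infinity gives $\int_{|x|>R}v\lesssim\sigma^{-2}$. Hence, for large $A_0$,
\begin{equation*}
\int_{\Rr^2}\left(|\nabla j|^2+\tfrac12vj^2\right)\le\frac{2\pi}{\ln(R/a)}+C\sigma^{-2}\le\frac u2,\qquad\|\nabla j\|_{L^1}\lesssim R.
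\end{equation*}
Let $\cJ$ be multiplication by $\prod_{i<k}j(x_i-x_k)$ on Fock space. Our trial state is
\begin{equation}
\Gamma_2=\cJ\Gamma_1\cJ+\delta\,|0\rangle\langle0|,\qquad\delta=\Tr(1-\cJ^2)\Gamma_1.
\end{equation}
Since $1-\cJ^2$ is bounded by the number of pairs at distance less than $R$, we have $\delta\lesssim R^2\ell^2r^2\lesssim\sigma^{-26}$. The density of $\Gamma_2$ is at most that of $\Gamma_1$, which is $O(r)$. By Cauchy--Schwarz, the mean particle numbers of the two states differ by $O(\sqrt\delta\,\ell^2r)$.

\emph{Energy.} Let $\mathbb H$ be the Hamiltonian on the Fock space over $L^2(\Omega)$ with Dirichlet boundary conditions, and let $\mathbb H_0$ be its kinetic part. We use $\cJ\le j(x_i-x_k)\le1$ and $|\nabla_i\cJ|\le\sum_{k\ne i}|\nabla j(x_i-x_k)|$. For the coherent state $|\psi\rangle$, expanding the gradient and applying Young's inequality gives
\begin{equation*}
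\langle\psi|\cJ\mathbb H\cJ|\psi\rangle\le\|\nabla\psi\|_{L^2}^2+\frac u2\|\psi\|_{L^4}^4+2\|\nabla j\|_{L^1}\|\nabla\psi\|_{L^2}\|\psi\|_{L^6}^3+\|\nabla j\|_{L^1}^2\|\psi\|_{L^6}^6.
\end{equation*}
Averaging with \eqref{loc}, we find
\begin{equation}\label{energy}
\Tr(\mathbb H-\mu\Nn)\Gamma_2\le\ell^2\nu'\left(|\nabla\varphi|^2-\mu|\varphi|^2+\frac u2|\varphi|^4\right)+C\ell^2\sigma^{-3},
\end{equation}
where $\Nn$ is the number operator.

\emph{Entropy.} Write $\Gamma_1=\Gamma'+\Gamma''$ with $\Gamma'=\Gamma_1^{1/2}\cJ^2\Gamma_1^{1/2}$. Then $0\le\Gamma''\le\Gamma_1$ and $\Tr\Gamma''=\delta$. Operator monotonicity of the logarithm gives $S(\Gamma_1)\le S(\Gamma')+S(\Gamma'')$. The operators $\Gamma'$ and $\cJ\Gamma_1\cJ$ have the same nonzero eigenvalues, so concavity gives $S(\Gamma_2)\ge S(\Gamma')-\delta$. Since the Dirichlet heat kernel is bounded by the free one, $\ln\Tr\e^{-t\mathbb H_0}\lesssim\ell^2/t$. The Gibbs variational principle with $t=\sigma^{-13}$ therefore implies
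\begin{equation*}
S(\Gamma'')\le t\Tr\mathbb H_0\Gamma_1+C\delta\ell^2/t-\delta\ln\delta\lesssim\ell^2\sigma^{-3}.
\end{equation*}
Altogether,
\begin{equation}\label{entropy}
S(\Gamma_2)\ge(\ell/L)^2S(\Gamma)-C\ell^2\sigma^{-3}.
\end{equation}

\emph{Conclusion.} We place copies of $\Gamma_2$ periodically with period $\ell'=\ell+3b$, so that they are separated by corridors of width $b$. Let $\rho_2(x)$ be the density of $\Gamma_2$ and $\rho'=\ell'^{-2}\Tr\Nn\Gamma_2$. The variational principle and the equivalence of ensembles give \cite[Lemma~3 and Sec.~2.4]{MS}
\begin{equation*}
\ell'^2f(1,\rho')\le\Tr\mathbb H\Gamma_2-S(\Gamma_2)+\frac{\ell'^2}2\|\rho_2\|_{L^\infty}^2\int_{|x|>b}v.
\end{equation*}
The last term is $O(\ell^2r^2\sigma^{-2})=O(\ell^2\cE)$. By \eqref{soft}, \eqref{energy} and \eqref{entropy},
\begin{equation*}
P(\mu)\ge\mu\rho'-f(1,\rho')\ge(\ell/\ell')^2Q_L-C\cE.
\end{equation*}
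Since $|Q_L|\lesssim1+g\rho^2\lesssim\sigma$ and $b/\ell\le\sigma^{-4}$, we obtain $P(\mu)\ge\limsup_LQ_L-C\cE$. Together with \eqref{Pup} and \eqref{Q}, this proves \eqref{goal}.

\subsection{Final bound}\label{ss-final}

By convexity of the free energy, $f(1,\rho)=f_0+g\rho^2-\inf_\kappa\Phi(\kappa)$. Since $\inf_\kappa\alpha(g,\kappa)=g\Psi(g/m^2)$, the statement \eqref{main} is equivalent to
\begin{equation}\label{last}
\left|\inf_\kappa\Phi(\kappa)-\inf_\kappa\alpha(g,\kappa)\right|\lesssim\cE.
\end{equation}
Let $C_2$ be the constant in \eqref{goal}. By \eqref{window}, the infimum of $\alpha(g,\cdot)$ can be restricted to $|\kappa|\le\kappa_0$. Hence $\inf\Phi\le\inf\alpha+C_2\cE$.

For the reverse inequality, suppose first that $g\rho y\ge2C_2\cE$. Then \eqref{window} and \eqref{goal} give $\Phi(\pm\kappa_0)\ge\Phi(0)$. Since $\Phi$ is convex, its infimum can also be restricted to $|\kappa|\le\kappa_0$, and \eqref{last} follows.

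Otherwise $y<2C_2g\rho\ln\sigma$. This forces $\rs=0$. Indeed, if $\rs>0$, then $g/m^2\ge4\pi\e^{4\pi\rs}$ and thus $y\gtrsim1+\rs$, whereas $g\rho\ln\sigma\lesssim\sigma^{-1}(\ln\sigma)^2(1+\rs)$. With $\rs=0$, the bound \eqref{MS} states that $\inf\Phi\ge-C\cE$. On the other hand, Lemma~\ref{lem-alpha} gives $\inf\alpha\le\alpha(g,0)\lesssim g\rho y\lesssim\cE$. So \eqref{last} holds in this case as well, and the theorem is proved in the range \eqref{range}.

It remains to consider $\beta\ge\beta_1:=\epsilon_1/(g\rho)$, in the original units. For such $\beta$, Proposition~\ref{prop} shows that the sum of the three main terms in \eqref{main} equals
\begin{equation*}
\frac g2\rho^2+O\left(\frac1{\beta^2}+\frac{g\rho}\beta\ln(\sigma\beta\rho)\right)=\frac g2\rho^2+O\left(g^2\rho^2\ln\sigma\right).
\end{equation*}
The right side of \eqref{MS} is also $\frac g2\rho^2+O(g^2\rho^2\ln\sigma)$, which gives the upper bound. For the lower bound we use $f(\beta,\rho)\ge f(\beta_1,\rho)$ and apply \eqref{main} at $\beta_1$, where it has already been established. This completes the proof of Theorem~\ref{thm}. \qed

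\end{document}
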